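\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{pro}{Proposition}
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\theoremstyle{definition}
\newtheorem*{dei}{Definition}
\newtheorem*{Rq}{\sc Remark}
\newtheorem*{Ex}{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\fl}[1]{\lfloor #1 \rfloor}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\rk}{\mathop{\mathrm{rank}}}

\newenvironment{proo}{\begin{trivlist} \item{\sc {Proof.}}}
  {\hfill $\square$ \end{trivlist}}

\title{Free complexes, products of spheres and the algebraic rank conjecture}
\author{Claude}
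\date{Autonomous unpublished manuscript}

\subjclass[2020]{57S17, 20J05, 55M35, 13D22}
\keywords{Rank conjecture, free actions, products of spheres, elementary abelian groups, perfect complexes, Poincar\'e polynomials}

\begin{document}

\begin{abstract}
The rank conjecture predicts that $(\ZZ/p)^r$ can act freely on a product of $k$ spheres only if $r\le k$. Its algebraic form asks the same of a finite free chain complex with the homology of a product of $k$ spheres. This form was recently proved for $p=2$. We show that it is false for every odd prime. For all large $r$, we construct a finite complex of free $\ZZ[(\ZZ/p)^r]$-modules whose homology is that of a product of at most $0.998\,r$ spheres, with trivial action. The dimensions of the spheres do not depend on $p$ and can be taken to exceed any given bound. For large $p$, these complexes come from finite free $p$-local equivariant spectra, so the analogue of the conjecture in stable homotopy theory fails as well.
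\end{abstract}

\maketitle

\section*{Introduction}

The group $G=(\ZZ/p)^r$ acts freely on a product of $r$ odd spheres, with one cyclic factor rotating each sphere. The \emph{rank conjecture} says that one cannot use fewer spheres: if $G$ acts freely on a finite complex
$$X\simeq S^{n_1}\times\cdots\times S^{n_k},$$
then $r\le k$. It goes back to the theorems of P.A. Smith \cite{Smith} for one sphere, and of P. Conner \cite{Conner} and A. Heller \cite{Heller} for two. When the spheres have the same dimension, it was proved by G. Carlsson \cite{Carlsson82} for actions that are trivial on homology. A. Adem and W. Browder \cite{AB} removed this hypothesis for odd $p$. B. Hanke \cite{Hanke} settled the case $p>3\dim X$, and O.B. Okutan and E. Yal\c{c}{\i}n \cite{OY} treated spheres whose dimensions are large compared with their differences.\\

Several arguments in this subject use only the cellular chain complex of $X$. This is so for those of Heller and of Okutan--Yal\c{c}{\i}n, and for Browder's proof \cite{Browder} of Carlsson's theorem. They lead to the following statement, which we call the \emph{algebraic rank conjecture}.
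\begin{quote}
\emph{Let $C$ be a finite complex of finitely generated free $\ZZ G$-modules such that
$$H_*(C)\cong H_*(S^{n_1}\times\cdots\times S^{n_k};\ZZ),$$
with trivial action of $G$. Then $r\le k$.}
\end{quote}
The converse problem was solved in this setting by D. Benson and J. Carlson \cite{BC}, who constructed such complexes of projectives, with $k$ equal to the rank, for all finite groups.\\

A product of $k$ spheres has total Betti number $2^k$. The algebraic rank conjecture is therefore a special case of the algebraic form of Carlsson's conjecture \cite{Carlsson86}, according to which a finite free $\FF_pG$-complex with non-zero homology has total Betti number at least $2^r$. This stronger statement has now been decided. K. VandeBogert \cite{VdB} proved it for $p=2$, and so obtained both rank conjectures at that prime. For odd $p$, it had been disproved by S. Iyengar and M. Walker \cite{IW}, who found a complex with $r=8$ and total Betti number $252$.

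The example of Iyengar and Walker leaves the case of spheres undecided. The total Betti numbers of its tensor powers are not powers of two, and homology classes cannot be added to a free complex one at a time. There are also constraints that depend on the degrees of the classes: by Browder's theorem, spheres of equal dimension never give a counterexample. So two questions remain. Is the homology of a product of spheres special enough to force $r\le k$ at an odd prime? If it is not, can the deficit $r-k$ be large? We answer both.\\

\emph{The algebraic rank conjecture is false at every odd prime, and $r-k$ can be a positive fraction of $r$.} More precisely, Theorem~\ref{Main} provides, for all large $r$, a complex $C$ as above with
$$k\le 0.998\,r \quad\text{for } p\ge 3, \qquad\qquad k\le 0.972\,r\quad\text{for } p\ge 7.$$
The dimensions $n_i$ are explicit, independent of $p$, and at least as large as any number given in advance. The proportion of odd spheres can be made arbitrarily small, although for an action on a space only the odd spheres are expected to contribute to the rank.\\

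The proof treats the question as a tiling problem. The Poincar\'e polynomials of projective complexes can be added, shifted and multiplied. We have to write $\prod_i(1+y^{n_i})$ \emph{exactly} as a sum of shifted Poincar\'e polynomials. The tiles that we start from are those of Iyengar and Walker. In Section~\ref{Polynomials}, we recall their construction, over $\ZZ$ and with arbitrarily high connectivity.

A free complex maps to any sufficiently connected one, and the cone of this map has lost its bottom class. In Section~\ref{Pairs}, we use such cones to produce two tiles whose difference is the Poincar\'e polynomial of a single sphere. Exchanging one for the other makes a local correction.

In Section~\ref{Absorption}, these exchanges are assembled into a polynomial that remains realizable after any bounded non-negative modification of its coefficients, up to a fixed factor. It absorbs the rounding errors of an expansion in powers of one tile. The plan of setting aside a flexible piece, covering almost everything, and letting that piece take up the rest is the absorbing method of V. R\"odl, A. Ruci\'nski and E. Szemer\'edi \cite{RRS}. In Section~\ref{Spheres}, we choose a product of spheres whose Betti numbers vary slowly enough for the expansion to succeed.\\

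The counterexample is stated in Section~\ref{Conjecture}, together with its realization by spectra. We do not construct an action on a space, and the topological rank conjecture remains open for odd $p$. Our result shows that a proof of it must use more than the equivariant chain complex, in contrast with the case $p=2$. Appendix~\ref{Projective} contains three standard lemmas on complexes over group rings.\\

All groups are finite and all complexes are homologically graded. An interval $[a,b]$ is a set of integers, and $|I|$ is the number of elements of an interval $I$.

\tableofcontents

\section{Poincar\'e polynomials of projective complexes}\label{Polynomials}

This section introduces the set of polynomials in which the whole construction takes place, and its first small elements.

\subsection{Admissible complexes}

We identify a real Laurent polynomial $f\in\RR[y^{\pm1}]$ with the sequence of its coefficients. Inequalities, supports and integer parts $\fl{f}$ always refer to coefficients. When $f\ge0$, each coefficient is at most the \emph{mass} $f(1)$. For an interval $I$, we put $\un_I:=\sum_{j\in I}y^j$.

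\begin{dei}[Admissible complex]
A complex of $\ZZ G$-modules is \emph{admissible} if it is a bounded complex of finitely generated projective modules whose homology groups are free abelian, with trivial action of $G$. Its \emph{Poincar\'e polynomial} is $\sum_j \rk H_j\cdot y^j$. We denote by $\Po(G)\subset\NN[y^{\pm1}]$ the set of Poincar\'e polynomials of admissible complexes.
\end{dei}

\begin{pro}\label{Operations}
The set $\Po(G)$ is stable under sums, under multiplication by $\NN[y^{\pm1}]$ and under the substitution $y\mapsto y^{-1}$. We have $\Po(G)\cdot\Po(G')\subset\Po(G\times G')$, and $\Po(1)=\NN[y^{\pm1}]$.
\end{pro}

\begin{proo}
Use direct sums, shifts, the dual $\Hom_\ZZ(-,\ZZ)$ and the tensor product over $\ZZ$. The homology groups are free, so the universal coefficient and K\"unneth formulas have no torsion terms.
\end{proo}

\begin{Ex}
For odd $d$, let $E_d$ be the cellular complex of $S^d$ with its standard free action of $\ZZ/p=\langle g\rangle$. It has one copy of $\ZZ[\ZZ/p]$ in each degree $0,\ldots,d$. The differentials are alternately $g-1$ and the norm $1+g+\cdots+g^{p-1}$. Hence $1+y^d\in\Po(\ZZ/p)$.
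\end{Ex}

\subsection{Cancellation of the bottom classes}

\begin{lem}\label{Cancellation}
Let $1+U$ and $1+V$ belong to $\Po(G)$, where $U$ is supported in $[1,\alpha]$ and $V$ in degrees at least $\alpha+2$. Then $yU+V\in\Po(G)$.
\end{lem}

\begin{proo}
Let $A$ and $B$ be admissible complexes with these Poincar\'e polynomials. By Lemma~\ref{Range}, we may suppose that $A$ is concentrated in degrees $0,\ldots,\alpha$ and $B$ in non-negative degrees. The complex $B$ is exact in degrees $1,\ldots,\alpha+1$. So the usual lifting argument gives a chain map $A\to B$ which induces an isomorphism on $H_0=\ZZ$.

Consider the long exact sequence of its cone. The homology of the cone vanishes in degrees $j\le1$. It is isomorphic to $H_{j-1}(A)$ for $2\le j\le\alpha+1$, and to $H_j(B)$ for $j\ge\alpha+2$. These are isomorphisms of $G$-modules. Hence the cone is admissible, with Poincar\'e polynomial $yU+V$.
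\end{proo}

\subsection{Sparse families}

\begin{dei}[Sparse family]
Let $\rho\ge2$ and $\lambda\ge1$ be integers. A \emph{sparse family of type $(\rho,\lambda)$} for $G$ consists of a polynomial $N_d\in\Po(G)$ for each odd $d\ge3$, such that $N_d(1)=\rho$ and $N_d-1$ is supported in $[d,\lambda d]$.
\end{dei}

If $(N_d)$ is of type $(\rho,\lambda)$ for $G$, then $(N_d^{\,s})$ is of type $(\rho^s,s\lambda)$ for $G^s$. The complexes $E_d^{\otimes r}$ give a family of type $(2^r,r)$ for $(\ZZ/p)^r$.

Smaller families come from the construction of Iyengar and Walker. It rests on the following Lefschetz property \cite[Proposition~2.1]{IW}. Let $\Lambda$ be the exterior algebra on $x_1,\ldots,x_{2\nu}$ over a field of characteristic $0$, or of characteristic greater than $(\nu+1)/2$. Then multiplication by
$$\omega:=x_1x_2+x_3x_4+\cdots+x_{2\nu-1}x_{2\nu}$$
from $\Lambda^j$ to $\Lambda^{j+2}$ is injective for $j\le\nu-1$ and surjective for $j\ge\nu-1$.

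\begin{pro}[after \cite{IW}]\label{IW}
Let $\nu\ge1$ and let $p>(\nu+1)/2$ be a prime. The group $(\ZZ/p)^{2\nu}$ has a sparse family of type $(\rho_\nu,\,2\nu+3)$, where $\rho_\nu:=\binom{2\nu+2}{\nu+1}$.
\end{pro}

\begin{proo}
Let $\theta$ be the endomorphism of degree $d$ of $E_d$ which is multiplication by the norm from degree $0$ to degree $d$, and zero elsewhere. Its composites with the differential, on either side, are zero. It sends the generator of $H_0$ to a generator of $H_d$.

Let $\theta_i$ be $\theta$ acting on the $i$th factor of $E:=E_d^{\otimes2\nu}$, with the Koszul sign rule. The homology of $E$ is the exterior algebra over $\ZZ$ on $2\nu$ classes $x_i$ of degree $d$, and $\theta_i$ induces multiplication by $x_i$. So $\sum_i\theta_{2i-1}\theta_{2i}$ is an equivariant chain map of degree $2d$ which induces multiplication by $\omega$.

The homology of its cone consists of the cokernel of $\omega$, in degrees divisible by $d$, and of the kernel of $\omega$ shifted by $2d+1$, in degrees congruent to $1$ modulo $d$. These two sets of degrees are disjoint, so the group acts trivially. The kernel is free. The cokernel has no $p$-torsion, because $\omega$ has the same rank over $\FF_p$ as over $\mathbb{Q}$. Both have total rank $\binom{2\nu}{\nu}+\binom{2\nu}{\nu-1}=\rho_\nu/2$.

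We have $H_0=\ZZ$, and the other non-zero groups lie in degrees between $d$ and $(2\nu+2)d+1$. Lemma~\ref{Torsion} removes the torsion prime to $p$.
\end{proo}

\begin{Ex}
The value $\nu=4$ is allowed for every odd prime and gives $\rho_4=252<2^8$. The value $\nu=10$ is allowed for $p\ge7$ and gives $\rho_{10}=705432<2^{20}$.
\end{Ex}

\section{Pairs of complexes which differ by a sphere}\label{Pairs}

Until the end of Section~\ref{Spheres}, we fix a group $G$ with a sparse family $(N_d)$ of type $(\rho,\lambda)$, and an odd integer $c\ge3$. We put
$$\sigma:=1+y^c,\qquad P:=N_3,\qquad \mu:=12\lambda^3 .$$
We first construct two elements of $\Po(G)$ whose difference is $\sigma$. Then we derive two rules for passing from $G^{t-1}$ to $G^t$.

\subsection{Construction of the pairs}

\begin{pro}\label{Pair}
For every integer $D\ge c$, there exist $X_+,Y_+,X_-,Y_-\in\Po(G)$ such that
$$X_\pm-Y_\pm=\sigma\qquad\text{and}\qquad Y_\pm(1)\le3c\rho,$$
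where $Y_+$ is supported in $[D,\mu D]$ and $Y_-$ in $[-\mu D,-D]$.
\end{pro}

\begin{proo}
Choose odd integers
$$d_1\in[D+c,D+c+1],\qquad d_2\in[\lambda d_1+2,\lambda d_1+3],\qquad d_3\in[\lambda d_2+2,\lambda d_2+3],$$
and write $N_{d_i}=1+U_i$. By Lemma~\ref{Cancellation}, the polynomials $Z_{ij}:=yU_i+U_j$ belong to $\Po(G)$ for $i<j$. They have mass $2\rho-2$, they are supported in $[d_1+1,\lambda d_3]$, and they satisfy
\begin{equation}\label{Triangle}
Z_{12}+y^{-1}Z_{13}-y^{-1}Z_{23}=(1+y)U_1 .
\end{equation}
Let $\eta_+:=y^2+y^4+\cdots+y^{c-1}$ and $\eta_-:=y+y^3+\cdots+y^{c-2}$, so that $(1+y)(\eta_+-\eta_-)=y^c-y$. Define two elements of $\Po(G)$ by
\begin{align*}
X_+&:=y^cN_{d_1}+N_{d_3}+\eta_-\big(Z_{12}+y^{-1}Z_{13}\big)+\eta_+y^{-1}Z_{23},\\
Y_+&:=Z_{13}+\eta_+\big(Z_{12}+y^{-1}Z_{13}\big)+\eta_-y^{-1}Z_{23}.
\end{align*}
Formula~\eqref{Triangle} gives
$$X_+-Y_+=\sigma+(y^c-y)U_1-(\eta_+-\eta_-)(1+y)U_1=\sigma .$$
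The mass of $Y_+$ is $(3c-1)(\rho-1)$. Its support lies in $[d_1+1,\lambda d_3+c]$, and
$$\lambda d_3+c\le3\lambda^3d_1+c\le4\lambda^3d_1\le\mu D .$$
Finally, take $X_-(y):=y^cX_+(y^{-1})$ and $Y_-(y):=y^cY_+(y^{-1})$. The top degree of $Y_-$ is at most $c-d_1-1\le-D$.
\end{proo}

\subsection{Two rules}

\begin{dei}[Realizable polynomial]
A polynomial $f\in\NN[y^{\pm1}]$ is \emph{realizable at level $t$} if $\sigma^tf\in\Po(G^t)$. We denote the set of these polynomials by $\A_t$.
\end{dei}

Each $\A_t$ is stable under sums, and $\A_0=\NN[y^{\pm1}]$.

\begin{lem}\label{Rules}
Let $t\ge1$.
\begin{enumerate}
\item If $g\in\A_{t-1}$, then $Pg\in\A_t$.
\item Let $X,Y\in\Po(G)$ satisfy $X-Y=\sigma$, and let $h\in\NN[y^{\pm1}]$. If $u$ and $\sigma h-u$ belong to $\A_{t-1}$, then $u+Yh\in\A_t$.
\end{enumerate}
\end{lem}

\begin{proo}
Apply Proposition~\ref{Operations} to the identities
$$\sigma^tPg=(\sigma P)\cdot\sigma^{t-1}g\qquad\text{and}\qquad
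\sigma^t(u+Yh)=X\cdot\sigma^{t-1}u+Y\cdot\sigma^{t-1}(\sigma h-u).$$
\end{proo}

In the second rule, a change in $u$ appears in the result without being multiplied by a tile. For this reason, rounding errors will add up from one level to the next, and will not be multiplied by $\rho$.

\section{Absorption}\label{Absorption}

The goal of this section is Proposition~\ref{Criterion}. It reduces the realization of an integral polynomial to an approximate division with real coefficients.

\subsection{Parameters}\label{Parameters}

We fix integers $n\ge1$, $m\ge3$, $K\ge\rho+2$, and $W$ with $mW\ge cn$. We put
$$w:=2mW,\qquad S:=(2\mu+2)w,\qquad K_t:=K+(n-t)(6c\rho+6)\quad\text{for } 0\le t\le n .$$
We also fix the polynomials $X_\pm$, $Y_\pm$ of Proposition~\ref{Pair} for $D=2w$.

Let $b_W:=1+y+\cdots+y^{W-1}$. For $0\le t\le n$, consider the convex cone
$$\Co_t:=\big\{\,\sigma^{n-t}\,b_W^m\,\varphi\ \big|\ \varphi\in\RR[y^{\pm1}],\ \varphi\ge0\,\big\}.$$
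It is stable under multiplication by non-negative polynomials, and $\Co_{t-1}=\sigma\,\Co_t\subset\Co_t$.

The polynomial $\kappa:=\sigma^nb_W^m$ is supported in $[0,w]$. For an interval $J=[a,b]$, we define
$$\psi_J:=\frac{\kappa}{\kappa(1)}\,\un_{[a-w,\,b]}\ \in\Co_0 .$$
It satisfies $\un_J\le\psi_J\le\un_{[a-w,\,b+w]}$, and its mass is $|J|+w$.

\subsection{Absorbers}

\begin{dei}[Absorber]
An \emph{absorber of level $t$} on an interval $I=[a,b]$ is a polynomial $\Phi\in\Co_t$, supported in $[a+w,b-w]$, such that $\fl{\Phi}+e\in\A_t$ for every integral polynomial $e$ with $0\le e\le K_t\un_I$.
\end{dei}

\begin{pro}\label{Absorber}
Let $0\le t\le n$. Every interval $I$ with $|I|\ge(t+1)S$ carries an absorber of level $t$ and of mass at most $(10c\rho)^tK_0|I|$.
\end{pro}

\begin{proo}
For $t=0$, take $\Phi=0$. Let $t\ge1$, and suppose that the statement holds at level $t-1$. Write $I=[a,b]$, and put
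$$K':=K_t+6c\rho+2=K_{t-1}-4,\qquad M:=(10c\rho)^{t-1}K_0|I| .$$
The intervals $J_+:=[a,b-S]$ and $J_-:=[a+S,b]$ cover $I$, because $|I|\ge2S$. Let $\widetilde{J}_\pm$ be $J_\pm$ enlarged by $w$ at both ends. These four intervals have at least $tS$ and at most $|I|$ elements. Choose absorbers $\Phi_\pm$ on $J_\pm$ and $\widetilde{\Phi}_\pm$ on $\widetilde{J}_\pm$, of level $t-1$ and of mass at most $M$. Note that $\widetilde{\Phi}_\pm$ is supported in $J_\pm$.

Since $\Co_{t-1}=\sigma\,\Co_t$, we can define $H_\pm\in\Co_t$ by
$$\sigma H_\pm=\Phi_\pm+\widetilde{\Phi}_\pm+(K'+2)\,\psi_{J_\pm}.$$
We have $0\le H_\pm\le\sigma H_\pm$, so $H_\pm$ is supported in $\widetilde{J}_\pm$. Its mass is at most $3M/2$. We claim that
$$\Phi:=\Phi_++Y_+H_++\Phi_-+Y_-H_-\ \in\Co_t$$
is the required absorber.

\smallskip
\emph{Support and mass.} The polynomial $Y_+H_+$ is supported in
$$[\,a-w+2w,\ b-S+w+2\mu w\,]=[a+w,b-w].$$
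The same holds for $Y_-H_-$ and for $\Phi_\pm$. The mass of $\Phi$ is at most $2M+9c\rho M\le10c\rho M$.

\smallskip
\emph{Corrections on one side.} Fix a sign, which we drop from the notation in this paragraph, except in $Y_\pm$ and $H_\pm$. Let $e$ be an integral polynomial with $0\le e\le K'\un_J$. Put
$$u:=\fl{\Phi_\pm}+e,\qquad h:=\fl{H_\pm},\qquad \widetilde{e}:=\sigma h-u-\fl{\widetilde{\Phi}_\pm}.$$
Then $u\in\A_{t-1}$. Each coefficient of $\sigma H_\pm-\sigma h$ lies between $0$ and $2$.

On $J$, the coefficients of $\psi_J$ are equal to $1$, so those of $\widetilde{e}$ are at least $(K'+2)-2-K'=0$. Outside $J$, the coefficients of $u$ and of $\widetilde{\Phi}_\pm$ vanish, so those of $\widetilde{e}$ are again non-negative. Moreover, $\widetilde{e}$ is supported in $\widetilde{J}$, and its coefficients are at most $(K'+2)+2=K_{t-1}$. Therefore $\sigma h-u=\fl{\widetilde{\Phi}_\pm}+\widetilde{e}$ belongs to $\A_{t-1}$. The second rule of Lemma~\ref{Rules} gives
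\begin{equation}\label{OneSide}
\fl{\Phi_\pm}+Y_\pm\fl{H_\pm}+e\ \in\A_t .
\end{equation}

\smallskip
\emph{Corrections on $I$.} The integral polynomial
$$Z:=\fl{\Phi_+}+Y_+\fl{H_+}+\fl{\Phi_-}+Y_-\fl{H_-}$$
satisfies $0\le\Phi-Z\le(2+6c\rho)\un_I$. In particular, $Z\le\fl{\Phi}$. Let $e$ be integral with $0\le e\le K_t\un_I$. Then
$$0\le\fl{\Phi}+e-Z\le K'\un_I .$$
Write this difference as $e_++e_-$, where $e_\pm$ is integral and $0\le e_\pm\le K'\un_{J_\pm}$. Adding the two instances of \eqref{OneSide} shows that $\fl{\Phi}+e\in\A_t$.
\end{proo}

\subsection{Expansion in powers of a tile}

\begin{pro}\label{Criterion}
Let $I$ be an interval, and let $\Phi_t$ be an absorber of level $t$ on $I$, for $1\le t\le n$. Put $\Psi:=\sum_{t=1}^nP^{n-t}\Phi_t$. Let $T\in\NN[y^{\pm1}]$ be supported in $I$. Suppose that there is a real polynomial $\Theta\ge0$ such that all the coefficients of
$$T-\Psi-P^n\Theta$$
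are greater than $-1$ and at most $K-\rho-2$. Then $T\in\A_n$.
\end{pro}

\begin{proo}
Define $F_0:=\Theta$ and $F_t:=\Phi_t+PF_{t-1}$, so that $F_n=\Psi+P^n\Theta$. Let $g_t:=\fl{F_t}$. The constant term of $P$ is $1$, so $F_0\le F_1\le\cdots\le F_n$. By hypothesis, $g_n\le T$. Hence every $g_t$ is supported in $I$. The integral polynomial
$$e_t:=g_t-Pg_{t-1}-\fl{\Phi_t}$$
satisfies $0\le e_t\le g_t$. Its coefficients are at most $\rho$, because $P(1)=\rho$. Thus $0\le e_t\le\rho\un_I$.

We have $g_0\in\A_0$. If $g_{t-1}\in\A_{t-1}$, then
$$g_t=Pg_{t-1}+\big(\fl{\Phi_t}+e_t\big)\in\A_t,$$
by the first rule of Lemma~\ref{Rules} and the definition of an absorber. In the last step, we may replace $e_n$ by $e_n+(T-g_n)$, which lies between $0$ and $K\un_I=K_n\un_I$. This gives $T\in\A_n$.
\end{proo}

\section{Products of spheres}\label{Spheres}

We now exhibit a product of spheres to which Proposition~\ref{Criterion} applies.

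\subsection{A product with almost constant Betti numbers}\label{Flat}

Let $i_0$ be the least integer such that $2^{i_0}\ge c$, and put $c_0:=(i_0+1)2^{i_0}$. For $a>i_0$, we define
$$\tau_a:=\prod_{0\le i<i_0}\big(1+y^{2^i+2^{i_0}}\big)\prod_{i_0\le i<a}\big(1+y^{2^i}\big).$$
This is the Poincar\'e polynomial of a product of $a$ spheres of dimension at least $c$. Exactly one of these dimensions is odd.

\begin{lem}\label{Box}
Let $L:=2^a$. The polynomial $\tau_a$ has mass $L$, it is supported in $[0,L+c_0]$, and $\tau_a\ge\un_{[c_0,\,L-1]}$.
\end{lem}

\begin{proo}
The first product has exactly one monomial $y^j$ in each residue class of exponents modulo $2^{i_0}$, and $0\le j<c_0$. Multiplying $y^j$ by the second product gives, once each, the exponents of that class which lie in $[j,j+L-1]$.
\end{proo}

\subsection{Realization}

\begin{thm}\label{Realization}
Fix $\rho$, $\lambda$, $c$ and an integer $m\ge3$. For every large enough $n$, there is an integer
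$$a\le\frac{n\log_2(11c\rho)}{m-2}+2\log_2n+2$$
such that $\sigma^n\tau_a^m\in\Po(G^n)$ for every group $G$ which has a sparse family of type $(\rho,\lambda)$.
\end{thm}

\begin{proo}
Put
$$W:=\big\lceil(11c\rho)^{n/(m-2)}\big\rceil,\qquad q:=3\lambda n,\qquad K:=(q+c_0)^m+\rho+2 .$$
Let $L=2^a$ be the power of two such that $n^2W\le L<2n^2W$. Then $a$ satisfies the stated bound. The number $W$ is exponential in $n$, whereas $q$ and $K_0$ are polynomial in $n$. Each inequality below which is claimed for large $n$ involves only $\rho$, $\lambda$, $c$, $m$ and $n$.

Let $T:=\tau_a^m$ and $I:=[0,m(L+c_0)]$. Then $T$ is supported in $I$. For large $n$, we have $mW\ge cn$ and
$$(n+1)S\le|I|\le3mn^2W .$$
Choose absorbers $\Phi_1,\ldots,\Phi_n$ on $I$ by Proposition~\ref{Absorber}, and let $\Psi=\sum_tP^{n-t}\Phi_t$. We can write $\Psi=b_W^m\varphi$ with $\varphi\ge0$. For large $n$,
\begin{equation}\label{Mass}
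\Psi(1)\le2(10c\rho)^nK_0|I|\le(11c\rho)^nW\le W^{m-1}.
\end{equation}
The polynomial $P^n$ is supported in $[0,q]$. So $\Psi$ is supported in $[\,w,\ m(L+c_0)-w+q\,]$.

\smallskip
\emph{Division of $T$ and $\Psi$.} The polynomial $Q:=P^n/\rho^n$ is non-negative, has mass $1$, and is supported in $[0,q]$. Hence $Q\,\un_{[i,\,j-q]}\le\un_{[i,\,j]}$ for every interval $[i,j]$. Let $\beta:=\un_{[c_0,\,L-1-q]}$. By Lemma~\ref{Box}, we have
$$\tau_a=Q\beta+R_1\qquad\text{and}\qquad b_W=Q\,b_{W-q}+R_2,$$
where $R_1$ and $R_2$ are non-negative, of mass $q+c_0$ and $q$ respectively. It follows that
$$T=Q\,\Theta_1+R_1^m\qquad\text{and}\qquad\Psi=Q\,\Theta_2+R_2^m\varphi,$$
where
$$\Theta_1:=\beta\sum_{i=0}^{m-1}\tau_a^{\,i}R_1^{m-1-i}\qquad\text{and}\qquad
\Theta_2:=b_{W-q}\,\varphi\sum_{i=0}^{m-1}b_W^{\,i}R_2^{m-1-i}.$$

\smallskip
\emph{Comparison of the quotients.} We show that $\Theta_1\ge\Theta_2$. We have $\Theta_2\ge0$ and $Q\Theta_2\le\Psi$, and the constant term of $Q$ is positive. So the support of $\Theta_2$ is contained in that of $\Psi$. By \eqref{Mass}, the coefficients of $\Theta_2$ are at most $\Theta_2(1)\le\Psi(1)\le W^{m-1}$.

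On the other hand, $\tau_a\ge\beta$ implies $\Theta_1\ge\beta^m$. The sequence of coefficients of $\beta^m$ is symmetric and unimodal, as a product of such sequences. Its support is $[mc_0,\,m(L-1-q)]$. The coefficient at distance $(m-1)W$ from the left end counts the ways of writing $(m-1)W$ as $j_1+\cdots+j_m$ with $0\le j_i<L-q-c_0$. For large $n$, we may choose $j_1,\ldots,j_{m-1}$ freely in $[0,W-1]$, so this coefficient is at least $W^{m-1}$.

Thus $\Theta_1$ has coefficients at least $W^{m-1}$ at all the points of the support of $\beta^m$ whose distance to both ends is at least $(m-1)W$. These points include the support of $\Psi$, because
$$w-m(1+q+c_0)-q\ge(m-1)W$$
for large $n$. This proves that $\Theta_1\ge\Theta_2$.

\smallskip
\emph{Conclusion.} The polynomial $\Theta:=(\Theta_1-\Theta_2)/\rho^n$ is non-negative, and
$$T-\Psi-P^n\Theta=R_1^m-R_2^m\varphi .$$
The mass of $R_1^m$ is $(q+c_0)^m=K-\rho-2$. The mass of $R_2^m\varphi$ is $(q/W)^m\Psi(1)\le q^m/W$, which is less than $1$ for large $n$. Proposition~\ref{Criterion} gives $T\in\A_n$, that is $\sigma^n\tau_a^m\in\Po(G^n)$.
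\end{proo}

\section{The algebraic rank conjecture}\label{Conjecture}

We apply Theorem~\ref{Realization} to the families of Proposition~\ref{IW}, and then lift the resulting complexes to spectra.

\subsection{A counterexample at every odd prime}

For $\nu\ge1$, let
$$\gamma_\nu:=\frac{1}{2\nu}\log_2\binom{2\nu+2}{\nu+1}.$$
We have $\gamma_4=0.9971\ldots$ and $\gamma_{10}=0.9714\ldots$

\begin{thm}\label{Main}
Let $\nu\ge1$ and $c\ge1$ be integers, and let $\varepsilon>0$. For every large enough $r$, there are integers $n_1,\ldots,n_k\ge c$, of which at most $\varepsilon r$ are odd, with
$$k\le(\gamma_\nu+\varepsilon)\,r$$
and with the following property. For every prime $p>(\nu+1)/2$, there is a complex $C$ of finitely generated free $\ZZ[(\ZZ/p)^r]$-modules, concentrated in degrees $0,\ldots,n_1+\cdots+n_k$, such that
$$H_*(C)\cong H_*(S^{n_1}\times\cdots\times S^{n_k};\ZZ),$$
with trivial action of $(\ZZ/p)^r$.

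In particular, one can take $k\le0.998\,r$ for all odd primes, and $k\le0.972\,r$ for all primes $p\ge7$.
\end{thm}

\begin{proo}
We may suppose that $c$ is odd and at least $3$. Choose $m\ge3$, and then $s\ge1$, so large that $1/(2\nu s)<\varepsilon$ and
\begin{equation}\label{Ratio}
\frac{1}{2\nu s}\Big(1+\frac{m}{m-2}\log_2\big(11c\rho_\nu^{\,s}\big)\Big)<\gamma_\nu+\varepsilon .
\end{equation}
By Proposition~\ref{IW}, the group $G:=(\ZZ/p)^{2\nu s}$ has a sparse family of type $(\rho_\nu^{\,s},\,s(2\nu+3))$. This type does not depend on $p$.

Write $r=2\nu sn+r'$ with $0\le r'<2\nu s$. For large $r$, Theorem~\ref{Realization} gives an integer $a$, independent of $p$, such that $\sigma^n\tau_a^m\in\Po(G^n)$. Since $\sigma\in\Po(\ZZ/p)$, we obtain $\sigma^{n+r'}\tau_a^m\in\Po((\ZZ/p)^r)$. By Lemma~\ref{Free}, the polynomial
$$\sigma^{n+r'+1}\,\tau_a^m$$
is the Poincar\'e polynomial of an admissible complex of free modules, concentrated in the required degrees.

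It is also the Poincar\'e polynomial of a product of $k=n+r'+1+ma$ spheres of dimension at least $c$. Of these, $n+r'+1+m$ are odd, which is at most $\varepsilon r$ for large $r$. The bound on $a$ and inequality~\eqref{Ratio} give $k\le(\gamma_\nu+\varepsilon)r$ for large $r$. For the last assertion, take $\nu=4$ and $\nu=10$.
\end{proo}

\begin{cor}
The algebraic rank conjecture holds for the prime $p$ if and only if $p=2$.
\end{cor}

\begin{proo}
For odd $p$, apply Theorem~\ref{Main}. For $p=2$, VandeBogert \cite{VdB} proved that a finite free $\FF_2[(\ZZ/2)^r]$-complex with non-zero homology has total Betti number at least $2^r$. Applied to $C\otimes\FF_2$, this gives $2^k\ge2^r$.
\end{proo}

\begin{Rq}
The complexes of Iyengar and Walker enter only through the type of their sparse family. The same proof turns any sparse family of type $(\rho,\lambda)$ for $(\ZZ/p)^{r_0}$ into complexes with $k\le(r_0^{-1}\log_2\rho+\varepsilon)r$. We do not know the best possible ratio $k/r$, nor the least $r$ for which the algebraic rank conjecture fails. The values of $r$ given by our proof are very large.
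\end{Rq}

\subsection{Realization by spectra}

Let $\mathbb{S}_{(p)}[G]$ be the group ring of $G$ over the $p$-local sphere spectrum. By a \emph{finite free $p$-local $G$-spectrum}, we mean a module over $\mathbb{S}_{(p)}[G]$ built from finitely many free cells.

\begin{cor}\label{Spectra}
For every large $r$, there is a product $X$ of at most $0.972\,r$ simply connected spheres with the following property. For every prime $p\ge7$ such that $2p-3>\dim X$, the spectrum $(\Sigma^\infty X_+)_{(p)}$ underlies a finite free $p$-local $(\ZZ/p)^r$-spectrum.
\end{cor}

\begin{proo}
Let $X$ and $C$ be given by Theorem~\ref{Main} for $\nu=10$ and $c=3$. The first positive $p$-local stable stem lies in degree $2p-3$. So the Hurewicz map of a connective $p$-local spectrum is onto in degrees at most $2p-3$.

We build skeleta $Z^{(j)}$ with cellular complex $C_{\le j}\otimes\ZZ_{(p)}$, starting from a free module on a basis of $C_0$. The boundary of a basis element of $C_{j+1}$ is a class in $H_j(Z^{(j)})$. It is the Hurewicz image of a map $S^j\to Z^{(j)}$, along which we attach a free cell.

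The last skeleton has free $p$-local homology, and every class is spherical. Its underlying spectrum is therefore a wedge of $p$-local spheres with the Betti numbers of $X$. The same is true of $(\Sigma^\infty X_+)_{(p)}$.
\end{proo}

\begin{Rq}
For $p>3\dim X$, Hanke's theorem \cite{Hanke} shows that $(\ZZ/p)^r$ does not act freely on a finite complex homotopy equivalent to $X$. So that theorem has no analogue for chain complexes or for spectra, even though the prime is large compared with the dimension. The original complexes of \cite{IW} were shown not to come from spaces by H. R\"uping and M. Stephan \cite{RS}, using cup products.
\end{Rq}

\appendix

\section{Projective complexes over group rings}\label{Projective}

The three lemmas of this appendix are standard. We prove them in the form in which they are used above.

\subsection{Range of degrees}

\begin{lem}\label{Range}
An admissible complex whose homology lies in degrees $\alpha,\ldots,\beta$ is homotopy equivalent to an admissible complex concentrated in these degrees.
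\end{lem}

\begin{proo}
Suppose that the lowest non-zero term $C_j$ has $j<\alpha$. Then the differential $C_{j+1}\to C_j$ is onto, so it splits, and we can remove a contractible summand. Repeating this removes all the terms below degree $\alpha$. Now apply the same argument to the dual complex, whose homology lies in degrees $-\beta,\ldots,-\alpha$.
\end{proo}

\subsection{Torsion prime to $p$}

\begin{lem}\label{Torsion}
Let $G$ be a $p$-group, and let $C$ be a bounded complex of finitely generated projective $\ZZ G$-modules. Suppose that $H_*(C)$ has no $p$-torsion and that $G$ acts trivially on it. Then there is an admissible complex with the same Betti numbers.
\end{lem}

\begin{proo}
Let $T_*$ be the torsion subgroup of $H_*(C)$. Its order is prime to $|G|$, so it is cohomologically trivial. By \cite[Theorem~VI.8.12]{Brown}, it has projective dimension at most $1$ over $\ZZ G$. Hence there is a bounded complex $F$ of finitely generated projective modules with $H_*(F)=T_*$.

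As $F$ is a complex of free abelian groups, some $\ZZ$-linear chain map $f\colon F\to C$ induces the inclusion of $T_*$. The equivariant map $\sum_{g\in G}gfg^{-1}$ induces $|G|$ times this inclusion, which is injective with the same image. Its cone has homology $H_*(C)/T_*$.
\end{proo}

\subsection{From projective to free}

\begin{lem}\label{Free}
Let $f\in\Po(G)$ be supported in $[0,\beta]$, and let $c$ be a positive odd integer. Then $(1+y^c)f$ is the Poincar\'e polynomial of an admissible complex of free modules concentrated in degrees $0,\ldots,\beta+c$.
\end{lem}

\begin{proo}
By Lemma~\ref{Range}, $f$ is the Poincar\'e polynomial of an admissible complex $C$ concentrated in degrees $0,\ldots,\beta$. The direct sum of $C$ and of its shift by $c$ has Euler characteristic zero in $K_0(\ZZ G)$.

Add contractible projective complexes in degrees $(1,0)$, then $(2,1)$, and so on, until all the terms below the top degree $\beta+c$ are free. The top term is then stably free. It becomes free after adding a contractible free complex in the two top degrees.
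\end{proo}

\end{document}
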